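# Optimal comparison of moments for polynomials on the discrete cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\|f\|_q\le(2q/p-1)^{d/2}\|f\|_p$ for $1\le p<q<\infty$ and every Banach-space-valued function $f$ of degree at most $d$ on $\{-1,1\}^n$. The base of the exponential is optimal for all $p$ and $q$, already for real-valued functions. In particular, the least constant $C$ such that $\|f\|_2\le C^{\deg f}\|f\|_1$ is $\sqrt3$. In Gauss space the same inequality holds for all $0<p<q<\infty$.

## 1. Introduction

Consider a function $f$ on the discrete cube with values in a Banach space $X$, and its Walsh expansion
$$
f(x)=\sum_{S\subset\{1,\dots,n\}}\hat f(S)\prod_{i\in S}x_i,\qquad x\in\{-1,1\}^n. \tag{W}
$$
We say that $f$ has degree at most $d$ if $\hat f(S)=0$ whenever $|S|>d$. We write $\|f\|_p:=(\mathbb E\|f(x)\|^p)^{1/p}$, where $x$ is uniformly distributed. For real-valued $f$ of degree at most $d$, hypercontractivity gives two classical estimates (see [B] and [O, Chapter 9]).

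- **(A1)** $\|f\|_q\le(q-1)^{d/2}\|f\|_2$ for $q\ge2$.
- **(A2)** $\|f\|_2\le e^{d}\|f\|_1$. This follows from (A1) and Hölder's inequality on letting $q\to2^+$.

The base $\sqrt{q-1}$ in (A1) is optimal, but the base $e$ in (A2) is not. This leads to the following quantity.

**Definition 1.1.** Let $0<p<q<\infty$. Denote by $K_d(p,q)$ the supremum of $\|f\|_q/\|f\|_p$ over all $n$ and all nonzero $f:\{-1,1\}^n\to\mathbb R$ of degree at most $d$. Set
$$
C(p,q):=\sup_{d\ge1}K_d(p,q)^{1/d}.
$$

Taking products of functions of disjoint variables shows that $K_{d+d'}\ge K_dK_{d'}$. Hence $C(p,q)=\lim_{d\to\infty}K_d(p,q)^{1/d}$.

The problem of determining $C(1,2)$ was raised on MathOverflow in 2014. Eskenazis and Ivanisvili [EI] proved $C(1,2)\le2.69076$, together with bounds for other exponents and for vector-valued functions. Ivanisvili and Xie [IX] narrowed the range to
$$
\sqrt3\le C(1,2)<2.41 ,
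$$
and we know of no later improvement. For functions whose expansion (W) contains only sets of size exactly $d$, Ivanisvili and Tkocz [IT] obtained $\|f\|_2\le e^{d/2}\|f\|_1$. The bounds in this paragraph are quoted from memory, and none of them is used in our proofs.

We determine $C(p,q)$ for all $1\le p<q<\infty$. Our first theorem gives the upper bound.

**Theorem 1.1.** *Let $1\le p<q<\infty$ and let $X$ be a Banach space. If $f:\{-1,1\}^n\to X$ has degree at most $d$, then*
$$
\|f\|_q\le\Big(\frac{2q}{p}-1\Big)^{d/2}\|f\|_p. \tag{1.1}
$$

Our second theorem shows that the base cannot be lowered.

**Theorem 1.2.** *For all $0<p<q<\infty$ we have $C(p,q)\ge\sqrt{2q/p-1}$.*

Together they solve the problem.

**Corollary 1.1.** *If $1\le p<q<\infty$, then $C(p,q)=\sqrt{2q/p-1}$. In particular, $C(1,2)=\sqrt3$.*

**Remark 1.1.**

1. For $p=2$, inequality (1.1) extends (A1) to every Banach space with the same constant.
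2. Theorem 1.2 is known for $(p,q)=(1,2)$ by [IX], and for $p=2$ by the asymptotics of Hermite polynomials [LC]. Our examples are rescaled Hermite polynomials. The main contribution is Theorem 1.1.
3. Inequality (1.1) fails for small $p$, since $\prod_{i\le d}(1+x_i)$ has $\|f\|_q/\|f\|_p=2^{d(1/p-1/q)}$. We do not determine $C(p,q)$ for $p<1$, nor the best base for homogeneous expansions.

The method has a parallel in the work of Ishige, Petitt and Salani [IPS] on $F$-convexity, which builds on the convex envelope technique of [ALL]. They transform a solution $u$ of the heat equation into $v=F(u)$ and form the envelope
$$
\inf\{(1-\lambda)v(x_0,t)+\lambda v(x_1,t):\ x=(1-\lambda)x_0+\lambda x_1\}.
$$
The Lagrange condition at a minimizer controls the quadratic gradient term in the equation for $v$. The envelope is therefore a supersolution, and the comparison principle propagates an inequality satisfied by the initial datum.

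The following formal computation, included only as illustration, shows how a similar scheme can change an exponent. For a polynomial $f$ on $\mathbb R^n$, the function $v=\frac1p\log e^{t\Delta}|f|^p$ solves $\partial_tv=\Delta v+p|\nabla v|^2$. Let $P(z)=|z-a|^{-2}$ on the unit circle, where $0<a<1$, and let $\langle\cdot\rangle$ denote the mean over the circle. Define
$$
V(x,t):=\inf_{\xi\in\mathbb R^n}\big\langle v(x+P\xi,t)\big\rangle .
$$
The Lagrange condition is now $\langle P\,\nabla v\rangle=0$, and it implies
$$
|\langle\nabla v\rangle|^2\le\frac{2a^2}{1+a^2}\langle|\nabla v|^2\rangle .
$$
If $a^{-2}=2q/p-1$, the factor on the right is $p/q$. Thus $V$ is a supersolution of the equation with $q$ in place of $p$. The degree enters only at $t=0$, where subharmonicity gives $V\ge\log|f|+d\log a$.

On the cube there are no translations $x+P\xi$. We take the infimum over analytic discs instead, as in Poletsky's envelopes [P], and allow each coordinate a simple pole at $a$. The main step is to prove that this envelope is a supersolution of a discrete heat equation. Using the degree as a growth bound in a complex variable is also a central idea of [EI], where it is applied to the noise parameter.

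Section 2 contains four lemmas on the unit disc. Section 3 establishes the supersolution property and proves Theorems 1.1 and 1.2. Section 4 treats Gauss space, where all $p>0$ are allowed.

## 2. Preliminaries

Every real Banach space embeds isometrically in a complex one, so we assume that $X$ is complex. Fix $0<p<q<\infty$ and set
$$
r:=\frac qp,\qquad a:=\frac1{\sqrt{2r-1}},\qquad \psi(\kappa):=\frac{a+\kappa}{1+a\kappa},\qquad P(z):=\frac{z}{(z-a)(1-az)}.
$$
Then $0<a<1$ and $2(r-1)=(1-a^2)/a^2$. Moreover, $\kappa\le\psi(\kappa)\le1$ for $0<\kappa\le1$, and $P(z)=|z-a|^{-2}$ on the unit circle $\mathbb T$.

The word *holomorphic* means holomorphic near the closed unit disc. For a continuous function $N\ge0$ on $\mathbb T$, write
$$
\mathcal M(N):=\exp\langle\log N\rangle\in[0,\infty).
$$

**Lemma 2.1.** *Let $g$ be an $X$-valued function such that $(z-a)^dg(z)$ is holomorphic. Then $a^d\|g(0)\|\le\mathcal M(\|g\|)$.*

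**Proof.** The function $G(z)=\big(\frac{a-z}{1-az}\big)^dg(z)$ is holomorphic, so $\log\|G\|$ is subharmonic. Since $\|G\|=\|g\|$ on $\mathbb T$ and $G(0)=a^dg(0)$, the sub-mean value inequality gives the claim. □

The next lemma is a dual form of the Schwarz–Pick lemma.

**Lemma 2.2.** *Let $0<\kappa\le1$. There are rational functions $\alpha,\beta$ such that $(z-a)\alpha$, $(z-a)\beta$ and $\kappa\alpha+\beta$ are holomorphic, and*
$$
\alpha(0)=1,\qquad\beta(0)=0,\qquad|\alpha|+|\beta|=\psi(\kappa)\ \text{ on }\mathbb T.
$$

**Proof.** If $\kappa=1$, take $\alpha=1$ and $\beta=0$. Otherwise $w:=\psi(\kappa)\in(a,1)$. Define
$$
I(z):=\frac{w-z}{1-wz},\qquad\beta:=\frac{wP}{P(w)},\qquad\alpha:=\frac{w-\beta}{I}.
$$
Since $\beta(w)=w$, the function $\alpha$ has no pole at $w$. So the only pole of $\alpha$ and $\beta$ in the closed disc is a simple one at $a$. As $I(a)=\kappa$, the residues of $\kappa\alpha$ and $\beta$ at $a$ cancel. Clearly $\beta(0)=0$ and $\alpha(0)=1$.

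Finally,
$$
0<\frac1{P(w)}=1+a^2-a\Big(w+\frac1w\Big)<(1-a)^2\le\frac1P\quad\text{on }\mathbb T .
$$
Hence $0<\beta<w$ on $\mathbb T$, and there $|\alpha|=w-\beta$. □

We shall use Bonami's two-point inequality [B]: for real $\xi,\eta$ and $s\ge2$,
$$
\Big(\frac{|\xi+\eta|^s+|\xi-\eta|^s}2\Big)^{2/s}\le\xi^2+(s-1)\eta^2. \tag{2.1}
$$
We need the following extension, which reduces to (2.1) when $\kappa=1$.

**Lemma 2.3.** *Let $0<\kappa\le1$ and $A,B>0$. Then*
$$
2\Big(\frac{A^{2r}+\psi(\kappa)^rB^{2r}}2\Big)^{1/r}\le A^2+B^2+2(r-1)\frac{(A-\sqrt\kappa B)^2}{1+\kappa}. \tag{2.2}
$$

**Proof.** By homogeneity, assume that $\psi(\kappa)B^2=1$. Set
$$
b:=\frac{1-a}{1+a},\qquad\chi:=\sqrt\kappa B,\qquad\delta(y):=\frac1{r-1}\Big[2\Big(\frac{1+y^r}2\Big)^{1/r}-1-y\Big].
$$
Then $\kappa\le\chi^2\le1$, and a direct computation gives
$$
1-\chi^2=\frac{a(1-\kappa^2)}{a+\kappa},\qquad B^2-1=\frac{(1-a)(1-\kappa)}{a+\kappa}=(r-1)(1-b)\frac{1-\chi^2}{1+\kappa}.
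$$
Thus (2.2) is equivalent to
$$
\delta(A^2)\le\frac{(1-b)(1-\chi^2)+2(A-\chi)^2}{1+\kappa}.
$$
Replacing $1+\kappa$ by $1+\chi^2$ does not increase the right-hand side. So, with $y:=A^2$, it suffices to prove that
$$
\delta(y)\le T:=1+y+(y-b)c-2\sqrt y\,s,\qquad\text{where}\quad c:=\frac{1-\chi^2}{1+\chi^2},\quad s:=\frac{2\chi}{1+\chi^2}. \tag{2.3}
$$
Note that $c,s\in[0,1]$ and $c^2+s^2=1$.

Inequality (2.1) with exponent $2r$, $\xi=(1+\sqrt y)/2$ and $\eta=(1-\sqrt y)/2$ reads
$$
\delta(y)\le(1-\sqrt y)^2\quad\text{for all }y\ge0. \tag{2.4}
$$
If $y\ge b$, then $T\ge1+y-2\sqrt y$, and (2.3) follows from (2.4).

Now let $y<b$. By the Cauchy–Schwarz inequality and $b<1$,
$$
(b-y)c+2\sqrt y\,s\le\sqrt{(b-y)^2+4y}\le\sqrt{\frac{(b-y)^2}b+4y}=\sqrt b+\frac y{\sqrt b}.
$$
Hence $T\ge\ell(y):=1+y-\sqrt b-y/\sqrt b$. The function $\ell$ is affine and $\delta$ is convex. By (2.4), $\delta(b)\le(1-\sqrt b)^2=\ell(b)$. It therefore remains to check that
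$$
\delta(0)\le\ell(0)=1-\sqrt b. \tag{2.5}
$$

Put $t:=1-1/r=2b/(1+b^2)$. The Taylor coefficients of $2^t-1$ are nonnegative, their sum is $1$, and the first one is $\log2<0.7$. Hence $2^t-1\le0.7t+0.3t^2$, and
$$
\delta(0)=\frac{(1-t)(2^t-1)}t\le(1-t)(0.7+0.3t)=\frac{(1-b)^2(0.7+0.6b+0.7b^2)}{(1+b^2)^2}.
$$
Since
$$
(1-b)(0.7+0.6b+0.7b^2)=0.7-0.1b+0.1b^2-0.7b^3\le0.7,
$$
we obtain
$$
\delta(0)\le(1-\sqrt b)\,\frac{0.7(1+\sqrt b)}{1+2b^2}.
$$
The arithmetic–geometric mean inequality gives
$$
2b^2+0.1+0.1+0.1\ge4(0.002)^{1/4}\sqrt b\ge0.8\sqrt b.
$$
So the last fraction is at most $1$, which proves (2.5). □

**Lemma 2.4.** *Assume that $p\ge1$. Let $O_+$ and $O_-$ be holomorphic and zero-free, with $\kappa:=|O_+(a)/O_-(a)|\le1$. Then*
$$
\Big(\frac{|O_+(0)|^q+\psi(\kappa)^q|O_-(0)|^q}2\Big)^{1/q}\le\mathcal M\bigg(\Big(\frac{|O_+|^p+|O_-|^p}2\Big)^{1/p}\bigg). \tag{2.6}
$$

**Proof.** The function $(|O_+|^p+|O_-|^p)/2$ is positive and real-analytic on $\mathbb T$. Hence it equals $|W|^2$ on $\mathbb T$ for some zero-free holomorphic $W$. The right-hand side of (2.6) is then $|W(0)|^{2/p}$.

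Set $G_\pm:=O_\pm^{p/2}/W$, $A:=|G_+(0)|$ and $B:=|G_-(0)|$. Then
$$
\langle|G_+|^2\rangle+\langle|G_-|^2\rangle=2,\qquad|G_+(a)|=\kappa^{p/2}|G_-(a)|.
$$
For any holomorphic $G=\sum_jc_jz^j$, the Cauchy–Schwarz inequality gives
$$
|G(a)-G(0)|^2\le\frac{a^2}{1-a^2}\sum_{j\ge1}|c_j|^2.
$$
Consequently
$$
\langle|G|^2\rangle\ge|G(0)|^2+2(r-1)\big(|G(a)|-|G(0)|\big)^2.
$$
We apply this to $G_+$ and $G_-$, add the results, and minimize over the value of $|G_-(a)|$. This yields
$$
2\ge A^2+B^2+2(r-1)\frac{(A-\kappa^{p/2}B)^2}{1+\kappa^p}.
$$
Lemma 2.3, with $\kappa^p$ in place of $\kappa$, now gives
$$
A^{2r}+\psi(\kappa^p)^rB^{2r}\le2. \tag{2.7}
$$

The function $h(t):=-\log\psi(e^{-t})$ satisfies $h(0)=0$ and
$$
h'(t)=\frac{1-a^2}{1+a^2+2a\cosh t}.
$$
It is thus concave on $[0,\infty)$, and $h(pt)\le p\,h(t)$ because $p\ge1$. This means that $\psi(\kappa)^p\le\psi(\kappa^p)$. Hence (2.7) implies $A^{2r}+\psi(\kappa)^qB^{2r}\le2$, which is (2.6). □

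## 3. Proof of Theorems 1.1 and 1.2

Assume that $p\ge1$, and let $f:\{-1,1\}^n\to X$. We write points of $\mathbb C^2$ as $\gamma=(\gamma_+,\gamma_-)$, and identify $+1$ with $(1,0)$ and $-1$ with $(0,1)$. Then $f$ extends to the multilinear map on $(\mathbb C^2)^n$ given by
$$
f(\gamma^1,\dots,\gamma^n)=\sum_S\hat f(S)\prod_{i\in S}(\gamma^i_+-\gamma^i_-)\prod_{i\notin S}(\gamma^i_++\gamma^i_-). \tag{3.1}
$$

For $0\le k\le n$ and $\Gamma\in(\mathbb C^2)^k$, define
$$
u_k(\Gamma):=\big(\mathbb E_y\|f(\Gamma,y)\|^p\big)^{1/p},
$$
where $y$ is uniform on $\{-1,1\}^{n-k}$. For $k<n$, the definition and Minkowski's inequality give
$$
u_k(\Gamma)^p=\frac{u_{k+1}(\Gamma,1)^p+u_{k+1}(\Gamma,-1)^p}2, \tag{3.2}
$$
$$
u_{k+1}(\Gamma,\gamma)\le|\gamma_+|\,u_{k+1}(\Gamma,1)+|\gamma_-|\,u_{k+1}(\Gamma,-1). \tag{3.3}
$$
Identity (3.2) says that $u_k^p$ solves a discrete heat equation, in which one variable is averaged at each step.

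We call a $\mathbb C^2$-valued function $\gamma(z)$ an *admissible disc* if $(z-a)\gamma_+$, $(z-a)\gamma_-$ and $\gamma_++\gamma_-$ are holomorphic. For $x\in\{-1,1\}^k$, define the envelope
$$
U_k(x):=\inf\big\{\mathcal M(u_k\circ\Gamma):\ \Gamma=(\gamma^1,\dots,\gamma^k),\ \text{each }\gamma^i\text{ admissible},\ \Gamma(0)=x\big\}.
$$
In particular, $U_0=\|f\|_p$.

The following proposition is the counterpart of [IPS, Proposition 3.1]. It states that the envelope is a supersolution of (3.2) with $q$ in place of $p$.

**Proposition 3.1.** *For $0\le k<n$ and $x\in\{-1,1\}^k$,*
$$
\frac{U_{k+1}(x,1)^q+U_{k+1}(x,-1)^q}2\le U_k(x)^q .
$$

**Proof.** Let $\Gamma$ be a $k$-tuple of admissible discs with $\Gamma(0)=x$. The functions
$$
N_\pm(z):=u_{k+1}(\Gamma(z),\pm1)
$$
are continuous and nonnegative on $\mathbb T$.

Fix $\varepsilon>0$. Real trigonometric polynomials are dense in $C(\mathbb T;\mathbb R)$, so there are exponentials of polynomials $O_\pm$ with
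$$
N_\pm+\varepsilon\le|O_\pm|\le N_\pm+2\varepsilon\quad\text{on }\mathbb T .
$$
Multiplying by unimodular constants, we arrange that $O_\pm(a)>0$. Admissibility is symmetric in the two signs, so we may assume that $\kappa:=O_+(a)/O_-(a)\le1$.

Take $\alpha,\beta$ from Lemma 2.2 and define
$$
\gamma':=\Big(\frac{O_+(0)}{O_+},\,0\Big),\qquad\gamma'':=O_-(0)\Big(\frac\beta{O_+},\,\frac\alpha{O_-}\Big).
$$
The disc $\gamma'$ is holomorphic and $\gamma'(0)=(1,0)$. The disc $\gamma''$ satisfies $\gamma''(0)=(0,1)$ and has at most a simple pole at $a$. The residue of $\gamma''_++\gamma''_-$ at $a$ equals
$$
\frac{O_-(0)}{O_+(a)}\operatorname{Res}_a(\beta+\kappa\alpha)=0.
$$
Thus both discs are admissible.

By (3.3), on $\mathbb T$ we have
$$
u_{k+1}(\Gamma,\gamma')\le|O_+(0)|,\qquad u_{k+1}(\Gamma,\gamma'')\le|O_-(0)|\,(|\beta|+|\alpha|)=\psi(\kappa)|O_-(0)|.
$$
It follows that
$$
U_{k+1}(x,1)\le|O_+(0)|,\qquad U_{k+1}(x,-1)\le\psi(\kappa)|O_-(0)|.
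$$
Lemma 2.4, Minkowski's inequality and (3.2) now give
$$
\Big(\frac{U_{k+1}(x,1)^q+U_{k+1}(x,-1)^q}2\Big)^{1/q}\le\mathcal M\bigg(\Big(\frac{|O_+|^p+|O_-|^p}2\Big)^{1/p}\bigg)\le\mathcal M(u_k\circ\Gamma+2\varepsilon).
$$
We let $\varepsilon\to0^+$, using monotone convergence, and then take the infimum over $\Gamma$. □

**Proof of Theorem 1.1.** Iterating Proposition 3.1, we obtain
$$
\mathbb E\,U_n(x)^q\le U_0^q=\|f\|_p^q. \tag{3.4}
$$
Let $x\in\{-1,1\}^n$, and let $\Gamma$ be an $n$-tuple of admissible discs with $\Gamma(0)=x$. In (3.1), the factors $\gamma^i_++\gamma^i_-$ are holomorphic, and each factor $\gamma^i_+-\gamma^i_-$ has at most a simple pole at $a$. Since only sets with $|S|\le d$ contribute, $(z-a)^df(\Gamma(z))$ is holomorphic.

Lemma 2.1 gives $a^d\|f(x)\|\le\mathcal M(u_n\circ\Gamma)$. Taking the infimum over $\Gamma$, we get
$$
a^d\|f(x)\|\le U_n(x).
$$
Together with (3.4), this yields $\|f\|_q\le a^{-d}\|f\|_p$, which is (1.1). □

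**Proof of Theorem 1.2.** Here $p>0$ is arbitrary. Let $\mu$ be the standard Gaussian measure on $\mathbb R$, and let $H_d$ be the monic Hermite polynomials orthogonal for $\mu$. Set
$$
h_d(x):=\frac{H_d(\sqrt{2/p}\,x)}{\sqrt{d!}}.
$$
The function $h_d\big((x_1+\dots+x_n)/\sqrt n\big)$ has degree at most $d$ on $\{-1,1\}^n$. All moments of the normalized sum are bounded uniformly in $n$, so the central limit theorem gives
$$
K_d(p,q)\ge\frac{\|h_d\|_{L^q(\mu)}}{\|h_d\|_{L^p(\mu)}}. \tag{3.5}
$$

By Mehler's formula, for $0<t<1$,
$$
M_t(x):=\sum_{d\ge0}t^dh_d(x)^2=\frac1{\sqrt{1-t^2}}\exp\Big(\frac{2t\,x^2}{p(1+t)}\Big).
$$
The function $M_t$ belongs to $L^{p/2}(\mu)$ for every $t<1$. Since $h_d^2\le t^{-d}M_t$, we obtain
$$
\limsup_{d\to\infty}\|h_d\|_{L^p(\mu)}^{1/d}\le1.
$$

Suppose that $C(p,q)<1/a$. Then (3.5) gives $\|h_d\|_{L^q(\mu)}\le cL^d$ for some $c>0$ and $L<1/a$. It follows that $M_{a^2}=\sum_da^{2d}h_d^2$ belongs to $L^{q/2}(\mu)$. Here we use the triangle inequality if $q\ge2$, and the subadditivity of $s\mapsto s^{q/2}$ if $q<2$.

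However, $2a^2/(1+a^2)=p/q$, so $M_{a^2}^{q/2}$ is a positive multiple of $e^{x^2/2}$, which is not $\mu$-integrable. This contradiction proves that $C(p,q)\ge1/a$. □

## 4. Comparison of moments in Gauss space

In this section, norms are taken with respect to the standard Gaussian measure $\mu_n$ on $\mathbb R^n$. We make the formal computation of Section 1 rigorous.

In place of the comparison principle for the logarithmically transformed heat equation, we use its control-theoretic form, the Boué–Dupuis formula [BD] (see also [Bo]). Let $(B_t)$ be a standard Brownian motion in $\mathbb R^n$. For every bounded Borel function $\varphi$,
$$
\log\mathbb Ee^{\varphi(B_1)}=\sup_w\,\mathbb E\Big[\varphi\Big(B_1+\int_0^1w_t\,dt\Big)-\frac12\int_0^1|w_t|^2dt\Big], \tag{4.1}
$$
where $w$ ranges over progressively measurable processes with $\mathbb E\int_0^1|w_t|^2dt<\infty$.

**Theorem 4.1.** *Let $0<p<q<\infty$, and let $f:\mathbb R^n\to X$ be a polynomial of degree at most $d$. Then*
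$$
\|f\|_q\le\Big(\frac{2q}p-1\Big)^{d/2}\|f\|_p.
$$
*The base is optimal, already for $n=1$ and $X=\mathbb R$.*

**Proof.** Define
$$
\sigma(z):=1-\frac{(1-a^2)^2}{1+a^2}P(z).
$$
This function is real on $\mathbb T$, has a simple pole at $a$, and satisfies $\sigma(0)=1$. From $\langle P\rangle=(1-a^2)^{-1}$ and $\langle P^2\rangle=(1+a^2)(1-a^2)^{-3}$, we obtain
$$
\langle\sigma^2\rangle=\frac{2a^2}{1+a^2}=\frac pq. \tag{4.2}
$$

Fix $\varepsilon>0$ and set $\varphi:=\log\max\{\|f\|,\varepsilon\}$. For $x,\xi\in\mathbb R^n$, Lemma 2.1 applied to $f(x+\sigma(z)\xi)$ gives
$$
\varphi(x+\xi)\le d\log\frac1a+\big\langle\varphi(x+\sigma\xi)\big\rangle. \tag{4.3}
$$

Let $w$ be as in (4.1), and put
$$
\xi:=\int_0^1w_t\,dt,\qquad J:=\frac12\,\mathbb E\int_0^1|w_t|^2dt.
$$
For $s\in\mathbb R$, apply (4.1) to $p\min\{\varphi,m\}$ with the control $sw$, and let $m\to\infty$. This gives
$$
p\,\mathbb E\varphi(B_1+s\xi)\le\log\mathbb Ee^{p\varphi(B_1)}+s^2J.
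$$
We take $s=\sigma(z)$ and average over $\mathbb T$. By (4.2) and (4.3),
$$
q\,\mathbb E\varphi(B_1+\xi)-J\le qd\log\frac1a+\frac qp\log\mathbb Ee^{p\varphi(B_1)}.
$$

The right-hand side does not depend on $w$. By (4.1), it therefore bounds $\log\mathbb Ee^{q\min\{\varphi(B_1),m\}}$ for every $m$. Letting $m\to\infty$ and then $\varepsilon\to0^+$ proves the inequality. The polynomials $h_d$ in the proof of Theorem 1.2 show that the base is optimal. □

**Remark 4.1.** Carbery and Wright [CW, Theorem 8] proved that there is an absolute constant $c_0$ such that
$$
\mu_n(|f|\le\tau)\le c_0\Big(\frac{\tau}{\|f\|_{1/d}}\Big)^{1/d}
$$
for all $\tau>0$ and all nonzero real polynomials $f$ of degree at most $d$. Theorem 4.1 with $p=1/d$ and $q=2$ turns this into
$$
\mu_n\big(|f|\le\varepsilon\|f\|_2\big)\le2c_0\sqrt d\;\varepsilon^{1/d}.
$$
The usual form of this small-ball estimate has the factor $d$. The example $f(x)=x_1^d$, with $\varepsilon\to0^+$, shows that $\sqrt d$ is the correct order.

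## References

[ALL] O. Alvarez, J.-M. Lasry and P.-L. Lions, *Convex viscosity solutions and state constraints*, J. Math. Pures Appl. **76** (1997), 265–288.

[B] A. Bonami, *Étude des coefficients de Fourier des fonctions de $L^p(G)$*, Ann. Inst. Fourier **20** (1970), 335–402.

[Bo] C. Borell, *Diffusion equations and geometric inequalities*, Potential Anal. **12** (2000), 49–71.

[BD] M. Boué and P. Dupuis, *A variational representation for certain functionals of Brownian motion*, Ann. Probab. **26** (1998), 1641–1659.

[CW] A. Carbery and J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. **8** (2001), 233–248.

[EI] A. Eskenazis and P. Ivanisvili, *Polynomial inequalities on the Hamming cube*, Probab. Theory Related Fields **178** (2020), 235–287.

[IPS] K. Ishige, T. Petitt and P. Salani, *Preservation of $F$-convexity under the heat flow*, arXiv preprint (2026).

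[IT] P. Ivanisvili and T. Tkocz, *Comparison of moments of Rademacher chaoses*, Ark. Mat. **57** (2019), 121–128.

[IX] P. Ivanisvili and X. Xie, *Grokability in five inequalities*, arXiv preprint (2026).

[LC] L. Larsson-Cohn, *$L^p$-norms of Hermite polynomials and an extremal problem on Wiener chaos*, Ark. Mat. **40** (2002), 133–144.

[O] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.

[P] E. A. Poletsky, *Holomorphic currents*, Indiana Univ. Math. J. **42** (1993), 85–144.
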